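\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bD}{{\mathbb D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Fbar}{\overline{\bF}_p}
\newcommand{\hhat}{{\widehat h}}

\title{A uniform Mordell-Lang theorem for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For products of Drinfeld modules of generic characteristic, we show that a variety meets a submodule of finite rank in a union of cosets whose number is bounded in terms of degrees, dimensions and ranks alone. Away from translates of algebraic subgroups the bound is exponential in the rank, and we show that no exponential bound holds in general.
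\end{abstract}

\maketitle

\section{Introduction}

Faltings's theorem \cite{Fa} on subvarieties of abelian varieties has the following uniform version (see \cite{GGK}).

\begin{theorem}[Gao, Ge, K\"uhne]
\label{T:GGK}
Let $X$ be an irreducible subvariety of degree $D$ of a polarized complex abelian variety of dimension $g$, and let $\Gamma$ be a subgroup of finite rank $\rho$. Then $X\cap\Gamma$ is a union of at most $c(g,D)^{1+\rho}$ cosets of subgroups of $\Gamma$.
\end{theorem}

R\'emond \cite{Re} had obtained such a bound with a constant depending on the abelian variety. The case of curves is due to Dimitrov, Gao and Habegger \cite{DGH} and K\"uhne \cite{Ku}, and Ge \cite{Ge} treated points that are close to $\Gamma$ for the canonical height.

Denis \cite{De1} conjectured an analog of Faltings's theorem for $\bG_a^g$ under the action of Drinfeld modules. For powers of one Drinfeld module $\phi$, Scanlon \cite{Sc} settled the torsion case, with bounds depending on $\phi$. Ghioca \cite{Gh1,Gh2} allowed any finite rank, provided that $\phi$ does not descend to $\overline{\bF_q(t)}$ and that the variety contains no translate of a positive dimensional algebraic subgroup. Ghioca and Tucker \cite{GT} worked with arbitrary products over global fields. They proved the conjecture for finitely generated modules of rank one and, in the case of curves, for all modules of rank one. More recently the torsion case was proved for two Drinfeld modules of equal rank by Binyamini, Novikov and Saettone \cite{BNS}, and for pure uniformizable Anderson modules by Saettone \cite{Sa}.

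Our Theorem~\ref{main} extends the theorem of Ghioca and Tucker to every finite rank $\rho$ and every field, and makes it uniform: the number of cosets does not depend on the coefficients of the Drinfeld modules or of the variety. It also covers the points near $\Gamma$. Outside the translates of positive dimensional subgroups contained in the variety we find at most $c^{1+\rho}$ points, which is optimal up to the value of $c$. The exact analog of Theorem~\ref{T:GGK}, however, is false. A line in the square of the Carlitz module can require $\rho^{\rho/8}$ cosets. Our general bound is $(2+\rho)^{c(1+\rho)^2}$, and we do not know whether the square in its exponent can be removed.

Here is the idea of the proof. Near infinity, a Drinfeld module is conjugate to a power of Frobenius by a series $u$ in the inverse of Frobenius. The Galois group acts on $u$ through the representation at the infinite place studied by Yu \cite{Yu}. Points of large height are handled in the spirit of Mumford \cite{Mu} and Vojta \cite{Vo}, but in place of Roth's lemma or Dyson's lemma we prove an inequality resembling Ax's theorem \cite{Ax}. It turns algebraic relations into additive ones, and the Galois action on $u$ then identifies these. For small heights, we show that a curve with many small points has branches at infinity that are invariant under the same Galois action. Uniformity comes from carrying out both arguments in ultraproducts of fields with a height, as in the theory of globally valued fields \cite{BDHS}.

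Section~\ref{notation} contains the definitions and the statement of Theorem~\ref{main}, which is proved in Section~\ref{proofs}. The lower bounds are in Section~\ref{lower}.

\section{Notation and statement of the main result}
\label{notation}

Subvarieties are closed and reduced. The degree of a subvariety is the sum of the degrees of its components.

\subsection{Drinfeld modules}
Let $q$ be a power of a prime $p$, and let $A=\bF_q[t]$. Let $K\supset\bF_q$ be an algebraically closed field, and let $\theta\in K$ be transcendental over $\bF_q$. We write $\tau$ for the $p$-th power map. A \emph{Drinfeld module} (of generic characteristic) of rank $r\ge1$ is an action $a\mapsto\phi_a$ of the $\bF_q$-algebra $A$ on $\bG_a$ in which $\phi_t(x)=\theta x+\cdots$ is an $\bF_q$-linear polynomial of degree $q^r$.

Given Drinfeld modules $\phi_1,\dots,\phi_g$ of ranks $r_1,\dots,r_g\le r$, we denote by $\phi$ their coordinatewise action on $\bG_a^g$. The \emph{rank} of a $\phi$-submodule $\Gamma\subset K^g$ is the dimension of $\Gamma\otimes_A\bF_q(t)$.

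\subsection{Heights}
Choose an algebraically closed subfield $k_0\not\ni\theta$ such that $K$ is algebraic over $k_0(\theta)$. Such a field exists, because $\theta$ belongs to a transcendence basis. Let $h$ be the absolute logarithmic Weil height of $K$ over $k_0$, with $h(\theta)=1$. For a tuple we take the affine height, and for a linear subspace we take the projective height of its Pl\"ucker coordinates. The canonical height \cite{De2} of $x\in K^g$ is
$$\hhat(x)=\sum_{i=1}^g\lim_{n\to\infty}q^{-nr_i}h(\phi_{i,t^n}(x_i)).$$
It is subadditive. We put $\Gamma_\epsilon=\{\gamma+x:\gamma\in\Gamma,\ \hhat(x)\le\epsilon\}$.

\subsection{Special subgroups}
The polynomials $\Phi_i=\phi_{i,t}^{\,r!/r_i}$ all have the same degree $d=q^{r!}$, which we also write as $p^R$. Let $\Phi=(\Phi_1,\dots,\Phi_g)$.

\begin{definition}
A connected algebraic subgroup $H\subset\bG_a^g$ is special if $\Phi(H)\subset H$.
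\end{definition}

Special subgroups are $\phi$-submodules unless $r_i/r_j\in\{p,p^2,\dots\}$ for some $i$ and $j$ (see Lemma~\ref{special}). In that exceptional case submodules do not suffice even for torsion points, by \cite[Example 3.5]{BNS}.

\subsection{The uniform Denis-Mordell-Lang theorem}
For $V\subset\bG_a^g$, let $V^\circ$ be what remains of $V$ after removing all translates of positive dimensional algebraic subgroups that lie in $V$.

\begin{theorem}
\label{main}
Given $q,g,r,D$, there are constants $c,\epsilon>0$ with the following property. Let $\phi_1,\dots,\phi_g$ be Drinfeld modules of rank at most $r$ over any field $K$ as above. Let $V\subset\bG_a^g$ be a subvariety of degree at most $D$, and let $\Gamma\subset K^g$ be a $\phi$-submodule of finite rank $\rho$. Then:
\begin{itemize}
\item[(a)] $V\cap\Gamma_\epsilon$ is covered by at most $(2+\rho)^{c(1+\rho)^2}$ translates of special subgroups, each contained in $V$;
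\item[(b)] $V^\circ\cap\Gamma_\epsilon$ has at most $c^{1+\rho}$ elements.
\end{itemize}
\end{theorem}

In particular, $V\cap\Gamma$ is a union of at most $(2+\rho)^{c(1+\rho)^2}$ cosets $\gamma+(H\cap\Gamma)$ with $H$ special. An irreducible curve that is not a translate of a subgroup contains at most $c^{1+\rho}$ points of $\Gamma$. The case $\rho=0$ gives uniform Manin-Mumford and Bogomolov theorems.

\section{Proof of the main result}
\label{proofs}

\subsection{Preliminaries}
A constant is \emph{uniform} if it depends only on $q,g,r,D$. Outside arguments that take place in an ultraproduct, the letter $C$ and the symbol $\ll$ refer to uniform constants.

After scaling the coordinates, we may assume that each $\phi_{i,t}$ is monic, say of degree $e_i$ in $\tau$. Let $h(\phi)\ge1$ be the height of the tuple of all their coefficients. Let $h(V)$ be the height of the space of polynomials of degree at most $D$ vanishing on $V$; these polynomials cut out $V$.

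Suppose that the coefficients of $\phi_{i,t}$ are bounded by $b\ge1$ at some place. Then $|\Phi_i(x)|=|x|^d$ for $|x|>b$, so the roots of $\Phi_i^n$ are bounded by $b$. Consequently
\begin{equation}
\label{heights}
\Big|\hhat(x)-\sum_i h(x_i)\Big|\ll h(\phi),\qquad h\big((\tau^{-Rn}\Phi^j)_{0\le j\le n}\big)\ll h(\phi).
\end{equation}
Here the height of a family of Laurent polynomials in $\tau$ is the height of the tuple of their coefficients. For a matrix $\delta$ of such polynomials, with $\deg$ denoting the largest exponent of $\tau$, we have
\begin{equation}
\label{evaluation}
h(\delta(x))\le p^{\deg\delta}h(x)+h(\delta).
\end{equation}

We use the absolute Siegel lemma (compare \cite{RT}): for every $\eta>0$, a subspace of $K^n$ of dimension $m\ge1$ and height $B$ contains a nonzero vector of projective height at most $B/m+\eta$. Indeed, over a field of definition $L$, the Riemann-Roch theorem gives this with $\eta=(1+\operatorname{genus}L)/[L:k_0(\theta)]$, and we may replace $L$ by $L^{1/p^e}$.

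Let $\bD_K=K((\tau^{-1}))$ be the skew field of Laurent series in $\tau^{-1}$, and let $\cO=K[[\tau^{-1}]]$. The skew field of fractions $K(\tau)$ of $K\{\tau\}$ embeds in both $\bD_K$ and $K((\tau))$. If $\phi_{i,t}=\sum_{l\le e}a_l\tau^l$, where $e=e_i$, then the equation $\phi_{i,t}u_i=u_i\tau^{e}$ for $u_i=\sum_{j\ge0} c_j\tau^{-j}$ with $c_0=1$ reads
\begin{equation}
\label{recursion}
c_j^{p^e}-c_j=-\sum_{l<e}a_lc_{j-e+l}^{p^l}.
\end{equation}
We fix solutions and put $u=\operatorname{diag}(u_1,\dots,u_g)$, so that $\Phi=u\tau^Ru^{-1}$. The same computation shows that every element of $\bD_K$ of degree $n\ne0$ is conjugate to $\tau^n$. The centralizer of $\tau^n$ is the division algebra $\bF_{p^{|n|}}((\tau^{-1}))$, which is finite dimensional over its center.

\emph{Ultraproducts.} Several statements below assert that a uniform constant $N$ exists. To prove one, we suppose that there is a counterexample for each $N$, with fixed ranks $r_i$. We then form the ultraproduct $M$ of the fields $K$ along a nonprincipal ultrafilter. The field $M$ is algebraically closed and $\aleph_1$-saturated. The $\phi_i$, and varieties of bounded degree, give objects over $M$, with dimension and irreducibility preserved.

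To \emph{normalize} by positive numbers $B_N$ means to define $h$ and $\hhat$ on $M$ as the limits of $h/B_N$ and $\hhat/B_N$ in $[0,\infty]$. The elements of height zero form an algebraically closed field $k$. A subspace has height zero if and only if it is defined over $k$.

\begin{lemma}
\label{special}
\textup{(i)} If $\beta\in K(\tau)$ satisfies $\phi_{i,t}^m\beta=\beta\phi_{j,t}^n$ for some $m,n\ge1$, then $\Phi_i\beta=\beta\Phi_j$.

\textup{(ii)} A connected subgroup stable under a power of $\Phi$ is special. It is defined over the algebraic closure of the field generated by the coefficients of $\phi$. It is a $\phi$-submodule if no $r_i/r_j$ lies in $\{p,p^2,\dots\}$.

\textup{(iii)} The number of special subgroups of degree at most $N$ is bounded in terms of $q,g,r,N$.
\end{lemma}

\begin{proof}
(i) Let $\beta\ne0$. The formal exponentials \cite[Section 4.6]{Go} conjugate each $\phi_{i,a}$ to $a(\theta)$ in $K((\tau))$. They transform $\beta$ into a series $\beta'$ with $\theta^m\beta'=\beta'\theta^n$. Hence $\beta'=c\tau^s$ and $m=np^s$. Comparing degrees gives $r_j/r_i=p^s$, and the assertion follows. If $s=0$, then $\phi_{i,a}\beta=\beta\phi_{j,a}$ for all $a\in A$.

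(ii) A connected subgroup is determined by the left subspace of $K(\tau)^g$ spanned by its additive equations. Write a basis of this subspace in reduced echelon form $(\beta_{ij})$, indexing each row by its pivot. Stability under $\Phi^n$ means that $\Phi_i^n\beta_{ij}=\beta_{ij}\Phi_j^n$ for all $i,j$. So the first and third assertions follow from the proof of (i). The second holds because $u_i^{-1}\beta_{ij}u_j$ commutes with $\tau^R$, and so has coefficients in $\bF_d$.

(iii) Otherwise an ultraproduct would have uncountably many special subgroups, contrary to (ii).
\end{proof}

\subsection{The Galois action at infinity}
Let $k_1\subset K$ be algebraically closed. Let $L\subset K$ be a finitely generated extension of $k_1$ containing the coefficients of $\phi$, and let $\Delta=\Aut(K/L)$. The formula $\sigma(u)=u\,\omega(\sigma)$ defines a homomorphism
$$\omega=(\omega_1,\dots,\omega_g):\Delta\to\prod_i\mathcal D_i^\times,\qquad\mathcal D_i=\bF_{p^{e_i}}((\tau^{-1})),$$
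with $\deg(\omega_i(\sigma)-1)<0$. Part (i) of the next lemma is close to Mornev's criterion for good reduction \cite{Mo}.

\begin{lemma}
\label{monodromy}
\textup{(i)} If some coefficient of $\phi_{i,t}$ is not in $k_1$, then $\omega_i$ is nontrivial.

\textup{(ii)} If $\theta\notin k_1$, then $\omega(\sigma_0)-1$ is invertible for some $\sigma_0\in\Delta$, and the closed ring $\cA$ generated by $\omega(\Delta)$ and $(\omega(\sigma_0)-1)^{-1}$ contains an element $(\tau^{n_1},\dots,\tau^{n_g})$ with all $n_i>0$.
\end{lemma}

\begin{proof}
(i) Otherwise all the $c_j$ in \eqref{recursion} lie in $L$. Choose a discrete absolute value of $L$ over $k_1$ for which $b=\max|a_l|>1$. By induction $|c_j|\le b$, so $\lambda=\max|c_j|\ge1$ exists. Take the least $j$ with $|c_j|=\lambda$, and the largest $l$ for which $\mu=|a_l|\lambda^{p^l}$ is maximal. The coefficient of $\tau^{l-j}$ in $\phi_{i,t}u_i=u_i\tau^e$ has absolute value $\mu$. Hence $\lambda\ge\mu\ge b\lambda$, which is absurd.

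(ii) We first reduce to $k_1=\Fbar$. Choose a transcendence basis of $L$ over $k_1$ containing $\theta$. Choose a place $k_1\to\Fbar$ whose Gauss extension for this basis is finite on the coefficients of the minimal polynomials of the coefficients of $\phi$. Extend it to $\overline L$. The residue field of $L$ is finitely generated over $\Fbar$, and $\theta$ remains transcendental in it. The coefficients of $u$ are integral, and the decomposition group maps onto the residual Galois group. So the image of $\omega$ for the reduced modules is contained in $\omega(\Delta)$.

We may therefore write $L=L_0\Fbar$, where $L_0$ is the fraction field of a normal finitely generated $\bF_d$-algebra containing the coefficients of $\phi$. For a maximal ideal $w$ of this algebra, let $p^{f_w}$ be the size of the residue field. Let $\fp_w\in\bF_p[t]$ be the minimal polynomial of $\theta$ modulo $w$, and let $\sigma_w$ be a Frobenius element. We identify the center of $\mathcal D_i$ with $k_\infty=\bF_p((1/t))$ by $t=\tau^{e_i}$.

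If $\bar u_i$ is the reduction of $u_i$ at the chosen prime above $w$, then
$$\pi_{i,w}:=\omega_i(\sigma_w)\tau^{f_w}=\bar u_i^{-1}\tau^{f_w}\bar u_i$$
is conjugate to the Frobenius endomorphism of the reduction of $\phi_i$. Hence it is integral over $\bF_p[t]$, is not a unit, and divides a power of $\fp_w$ (see \cite[Section 4.12]{Go}). Fix one ideal $w_0$, and consider the $w$ with $\fp_w\ne\fp_{w_0}$. The element $\sigma_w^{f_{w_0}}\sigma_{w_0}^{-f_w}$ fixes $L$. Its image under $\omega_i$ is $\pi_{i,w}^{f_{w_0}}\pi_{i,w_0}^{-f_w}\ne1$. Any such element can serve as $\sigma_0$.

The ring $\cA$ is reduced and finite dimensional over the local field $\bF_p((\omega(\sigma_0)-1))$. So it is a product of division rings, and its image $\cA_i$ in $\mathcal D_i$ is one of the factors. Let $Z_i$ be the center of $\cA_i$, and let $Z_i'=k_\infty Z_i$. Since $\cA_i\otimes_{Z_i}Z_i'$ is simple, it embeds in $\mathcal D_i$. Thus $\cA_i$ is finite over $Z_i$, and $Z_i$ is a local field.

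The Galois group of $L_0$ acts on $Z_i'$ by conjugation, through a finite group on which $\Delta$ is trivial. After a finite constant extension of $L_0$, all $\pi_{i,w}$ therefore lie in the centralizer of $Z'_i$. The reduced norm $\nu_i$ of this centralizer restricts to a power, say the $m_i$-th, of the reduced norm of $\cA_i$. Hence
$$\chi_i(w)=\nu_i(\pi_{i,w})^{f_{w_0}}\nu_i(\pi_{i,w_0})^{-f_w}$$
lies in $Z_i$. Each $\nu_i(\pi_{i,w})$ is a product of conjugates of $\pi_{i,w}$. So $\chi_i(w)$ is algebraic over $\bF_p(t)$. Among the places where $t$ is finite it has a zero, and all such zeros lie above $\fp_w$.

Embed the $Z_i'$ in $\overline{k}_\infty$. Suppose that $\cA_i$ and $\cA_j$ are the same factor of $\cA$, allowing $i=j$. Let $\iota$ be any automorphism of $\overline k_\infty$ extending the resulting isomorphism $Z_i\to Z_j$. Then $\iota(\chi_i(w))^{m_j}=\chi_j(w)^{m_i}$. In particular, $t'=\iota(t)$ satisfies an irreducible equation $F(t,t')=0$ over $\bF_p$.

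At a zero of $\chi_j(w)$ where $t$ and $t'$ are finite, both $\fp_w(t)$ and $\fp_w(t')$ vanish. All but finitely many primes of $\bF_p[t]$ occur as $\fp_w$. So for all but finitely many $\alpha\in\Fbar$ there is an integer $a$ with $F(\alpha,\alpha^{p^a})=0$. For $\alpha\in\bF_{p^n}$ we may take $|a|\le n/2$. If no $F(X,X^{p^a})$ were identically zero, there would be only $O(p^{n/2})$ such $\alpha$. We conclude that $\iota(t)=t^{p^a}$ for some $a\in\mathbb Z$.

When $i=j$, the map $\iota$ is an isometry, so $a=0$. Thus $t$ is purely inseparable over each $Z_i$. For large $e$, the element $t^{p^e}$ of $Z_i$ maps to $t^{p^{e+a}}$ in $Z_j$. Choosing such an element in each factor of $\cA$ proves (ii).
\end{proof}

\begin{cor}
\label{invariance}
Assume that $\theta\notin k_1$. Let the left subspace $\Psi\subset\bD_K^g$ and the row vector $\eta\in\bD_K^g$ be invariant under all automorphisms of $K$ over some finitely generated extension of $k_1$. If $\beta\in K[\tau^{\pm1}]^g$ and $\beta u+\eta\in\Psi$, then there is $n_0\ge1$ such that $\beta\Phi^{nn_0}u\in\Psi$ for all $n\ge0$.
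\end{cor}

\begin{proof}
Let $L$ contain that extension and the coefficients of $\beta$ and $\phi$. The vectors $\beta u(\omega(\sigma)-1)$, for $\sigma\in\Delta$, span a subspace $\Psi'\subset\Psi$ that is stable under right multiplication by $\omega(\Delta)$. Being finite dimensional, it is stable under $\cA$. So it contains $\beta u$ and is stable under $(\tau^{n_1},\dots,\tau^{n_g})$. The entries of its reduced echelon basis satisfy $\tau^{n_i}\delta_{ij}=\delta_{ij}\tau^{n_j}$, which forces $n_i=n_j$ if $\delta_{ij}\ne0$. Hence $\Psi'$ is stable under right multiplication by $\tau^{n_0}$, where $n_0=n_1\cdots n_g$. Finally, $u\tau^R=\Phi u$.
\end{proof}

\subsection{Points of large height}
In a normalized ultraproduct, let $\widehat M$ be the completion of $\{x\in M:h(x)<\infty\}/k$ for the metric $h(x-y)$. We have $h(\delta(x))=p^{\deg\delta}h(x)$ for $\delta\in k[\tau^{\pm1}]$. Therefore $\widehat M$ is a left vector space over $\bD_k$.

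\begin{lemma}
\label{ax}
Let $x_1,\dots,x_s,y_1,\dots,y_n\in M$ have finite height. Suppose that in $\widehat M$ the $y_j$ are linearly independent over $k[\tau^{\pm1}]$ and lie in the $\bD_k$-span of the $x_i$. Then $\trdeg_kk(y_1,\dots,y_n)\ge n-2s$.
\end{lemma}

\begin{proof}
We may assume that the $x_i$ are also independent over $k[\tau^{\pm1}]$. Let $L=k(x,y)$ and $l=\trdeg_kL$. Suppose that $n-s>l$; it is enough to derive a contradiction from this.

If a nontrivial combination $\sum c_j\,dy_j$ with $c_j\in k$ vanishes in $\Omega_{L/k}$, then $\sum c_jy_j=y^p$ for some $y\in L$. On a normal projective model of $L$, choose among the $y_j$ with $c_j\ne0$ one whose maximal pole order is largest, and replace it by $y$. The hypotheses are preserved, and the sum of the maximal pole orders drops. So we may assume that the $dy_j$ are $k$-independent, and likewise the $dx_i$. After discarding $s$ of the $y_j$, we have $m=n-s>l$ elements $y_j$ such that the $dx_i$ and $dy_j$ together are $k$-independent.

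Let $\eta>0$, and let $J$ be a large integer. For an integer $e$, still larger, choose $z_i$ with $z_i^{p^e}+z_i=x_i$. Then $h(z_i)=p^{-e}h(x_i)$ and $dz_i=dx_i$. Write $y_j=\sum_i\delta_{ji}x_i$ in $\widehat M$, truncate the $\delta_{ji}$, and replace $x_i$ by $z_i^{p^e}$. For large $e$ this gives additive polynomials $\psi_j$ over $k$, with no linear terms and of degree $O(p^e)$, such that $w_j=y_j-\psi_j(z)$ has height at most $\eta/J$. Note that $dw_j=dy_j$. The implied constants do not depend on $\eta$, $J$ or $e$.

Consider the polynomials $Q$ over $k$ of degree at most $\eta p^e$ in each $z_i$ and at most $J$ in each $w_j$. They form a space of dimension at least $\eta^sp^{es}J^m$. Their values lie in
$$\sum_{0\le a_i<p^e}z_1^{a_1}\cdots z_s^{a_s}\,k[x,y]_{\deg\le O(J)},$$
which has dimension $O(p^{es}J^l)$. If $J$ is large in terms of $\eta$, then some nonzero $Q$ vanishes at $(z,w)$. Take one of least total degree. It is not a $p$-th power, so its gradient at $(z,w)$ is nonzero. This gradient has height $O(\eta)$, and it is an $M$-linear relation among the $dx_i$ and $dy_j$, because $L(z)/L$ is separable.

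As $\eta\to0$, the spans of the relations of height at most $\eta$ decrease, so they stabilize at a nonzero subspace. This subspace has height zero, so it is defined over $k$. This contradicts the independence of the differentials.
\end{proof}

\begin{prop}
\label{large}
For every sufficiently large uniform $N$ the following holds. Let $V$ have degree at most $D$, let $x_1,\dots,x_N\in V$, and let $n_1=0$ and $n_{j+1}\ge n_j+N$. Suppose that
$$\hhat(x_1)\ge N(h(\phi)+h(V)),\qquad\hhat(x_j-\Phi^{n_j}x_1)\le d^{n_j}\hhat(x_1)/N\quad\text{for all }j.$$
Then $x_j+H\subset V$ for some $j$ and some special $H\ne0$ of degree at most $N$.
\end{prop}

\begin{proof}
Take an ultraproduct of counterexamples, normalized by $\hhat(x_1)$. Then $\phi$, $u$ and $V$ are defined over $k$, and we have a point $x_j$ for each $j\ge1$. Raising to the power $d^{-n_j}$ defines an automorphism $a\mapsto a^{(j)}$ of $M$ that maps $k$ into $k$. Put $y_j=x_j^{(j)}$. Since $\tau^{-Rn_j}\Phi^{n_j}=u^{(j)}u^{-1}$, we obtain from \eqref{heights} and \eqref{evaluation} that
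$$y_j=u^{(j)}x^\flat\ne0\quad\text{in }\widehat M^g,\qquad\text{where }x^\flat=u^{-1}x_1.$$

Let $M_j$ be the finitely generated field generated by the coefficients of $\phi^{(j)}$. The $\theta^{(j)}$ are algebraically independent over $\bF_p$, because the gaps between the $n_j$ tend to infinity. Let $m=(g+1)(2g+1)$. The algebraic closure of a compositum of $m-1$ of the fields $M_j$ contains only boundedly many $\theta^{(j)}$. So if we choose $m$ indices at random in a long interval, then with positive probability each chosen $\theta^{(j)}$ is transcendental over the compositum of the other chosen fields. Fix such indices, and divide them into blocks $B_1,\dots,B_{g+1}$ of size $2g+1$.

Let $\Psi_l\subset\bD_k^g$ be spanned by those vectors $\sum\beta_ju^{(j)}$ that annihilate $x^\flat$, where $j$ runs over $B_1\cup\dots\cup B_l$ and $\beta_j\in k[\tau^{\pm1}]^g$. Put $\Psi_0=0$. For some $l$ we have $\Psi_l=\Psi_{l-1}$.

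Suppose that $\sum_{j\in B_l}\beta_jy_j=0$ in $\widehat M$, so that $\sum\beta_ju^{(j)}\in\Psi_{l-1}$. Fix $j\in B_l$, and let $k_1$ be the algebraic closure of the compositum of the other chosen fields. The space $\Psi_{l-1}$ and the other terms of the sum are defined over a finitely generated extension of $k_1$. Corollary~\ref{invariance}, applied to $\phi^{(j)}$ over $k$, gives
$$\beta_j(\Phi^{(j)})^{nn_0}y_j=0\qquad(n\ge0).$$
This has two consequences. First, the $k[\tau^{\pm1}]$-modules generated by the coordinates of the $y_j$, for $j\in B_l$, are in direct sum. Second, let $H_j$ be the identity component of the group defined by all additive polynomials $\beta$ over $k$ with $\beta(y_j)\in k$. Then $H_j$ is special for $\phi^{(j)}$, by Lemma~\ref{special}.

The dimension of $H_j$ is the rank of the $j$-th module, so it is positive. The locus of $y_j$ over $k$ lies in $y_j+H_j$. Lemma~\ref{ax} shows that
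$$\sum_{j\in B_l}\big(\dim H_j-\trdeg_kk(y_j)\big)\le2g.$$
Hence for some $j$ this locus equals $y_j+H_j$. It is contained in $V^{(j)}$. Undoing the automorphism, we find a special $H\neq0$ with $x_j+H\subset V$. The same then holds, with $H$ of bounded degree, for infinitely many of the counterexamples. This is a contradiction.
\end{proof}

\subsection{Points of small height}
In the next two lemmas we work in a normalized ultraproduct with $h(\phi)<\infty$. A point over $M$ is \emph{small} if $\hhat$ vanishes at it. By \eqref{heights}, small points have bounded height. By saturation, there are small elements that are transcendental over any given countable subfield. The ambient space may be any finite product of the $\phi_i$, with repetitions allowed.

\begin{lemma}
\label{fibers}
Let $W$ be irreducible with Zariski dense small points, and let the coordinates $x_1,\dots,x_n$ form a transcendence basis of $M(W)$. There is a countable field $M_1\subset M$ such that a point of $W$ is small whenever its first $n$ coordinates are small and algebraically independent over $M_1$.
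\end{lemma}

\begin{proof}
Let $x_l$ be another coordinate. For integers $J$ and $m$, consider the linearly independent polynomials
$$Y^b\prod_{i=1}^n\prod_{j=0}^m\Phi_i^j(X_i)^{a_{ij}},\qquad b<J,\quad a_{im}<J,\quad a_{ij}<d\ \ (j<m).$$
There are $J^{n+1}d^{mn}$ of them. On substituting $X_i=x_i$ and $Y=\Phi_l^m(x_l)$, they span a space of functions on $W$ of dimension $O(J^nd^{mn})$. Fix $J$ so that this is at most half their number, for all $m$.

The space of linear relations among these functions is cut out by evaluations at small points, and each evaluation vector has height $O(m)$. Siegel's lemma gives a nonzero relation $Q_m(X,Y)$ whose coefficients in our basis have height $O(m)$. Let $M_1$ contain the coefficients of $\phi$ and of all the $Q_m$, for all $l$. At a point $a$ as in the statement, $Q_m(a_1,\dots,a_n,Y)$ is a nonzero polynomial of height $O(m)$ with the root $\Phi_l^m(a_l)$. Thus $h(\Phi_l^m(a_l))=O(m)$, and $a_l$ is small.
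\end{proof}

Call a tuple in an extension of $M$ \emph{balanced} if its locus over $M$ has dense small points. Lemma~\ref{fibers} has the following consequence. If $x\notin M$, if $y,y'$ are algebraic over $M(x)$, and if $(x,y)$ and $(x,y')$ are balanced, then so is $(x,y,y')$.

\begin{lemma}
\label{curves}
Suppose that some coefficient of $\phi_{1,t}$ is not in $k$. Let $W\subset\bG_a^2$ be an irreducible curve with infinitely many small points for $(\phi_1,\phi_2)$. Then $W$ is a translate of a special subgroup.
\end{lemma}

\begin{proof}
Let $f$ be the equation of $W$, let $P=(x,y)$ be its generic point, and let $L=M(x,y)$. We may assume that $x,y\notin M$. Fix a pole $P_0$ of $x$, and extend the corresponding absolute value, which is trivial on $M$, to $\overline L$.

\emph{Step 1: values at $P_0$.} For $F$ in the perfect closure of $L$, let $e(F)$ be the infimum of the $\eta$ such that $F$ has height at most $\eta$ at all but finitely many small points of $W$. We claim that if $F$ is finite at $P_0$, then
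\begin{equation}
\label{value}
h(F(P_0))\le6\deg(x)\,e(F).
\end{equation}
We may assume that $F$ is nonconstant. The function $G=1/\tau^{-Rm}\Phi_1^m(x)$ has $e(G)=O(d^{-m})$. Let $Q(G,F)=0$ be the irreducible relation, of bidegree $(a,b)$. The ratio $a/b=\deg F/\deg x$ does not depend on $m$. The polynomials of bidegree less than $(2a,2b)$ form a space of dimension $4ab$, in which the multiples of $Q$ are cut out by $3ab$ evaluations at small points. By the lemmas of Siegel and Gauss, $Q$ has projective height at most $6(ae(G)+be(F))$.

The place $P_0$ accounts for a fraction at least $1/\deg x$ of the zeros of $G$. So $F(P_0)$ is a root of $Q(0,\cdot)$ of multiplicity at least $b/\deg x$. Letting $m\to\infty$ gives \eqref{value}.

\emph{Step 2: invariance of the branch.} For $P'\in\overline L^2$ and radii $\lambda=(\lambda_1,\lambda_2)$ in $|\overline L^\times|$, let $\|\cdot\|_{P',\lambda}$ be the supremum norm on the closed polydisc with center $P'$ and radii $\lambda$. It is defined on the perfect closure of $M[X,Y]$. Suppose that $\lambda_1,\lambda_2>1$. If $\delta$ is a diagonal matrix over $\bD_M$, then $\delta P$ denotes the value at $P$ of a sufficiently long truncation of $\delta$. The polydisc about $\delta P$ does not depend on the truncation.

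We claim that $\|\cdot\|_{u^{-1}P,\lambda}$ is invariant under $\Aut(M/k)$. We have
$$u^{-1}=(\tau^{-Rm}u^{-1}\tau^{Rm})\,\tau^{-Rm}\Phi^m.$$
Truncating the first factor at a fixed large order gives centers $P_m$ of our polydisc whose coordinates have $e\to0$ as $m\to\infty$.

Let $\mathcal P$ be the space of polynomials of degree at most $n$, and start with its monomial basis. Whenever two basis elements take nonzero values of the same absolute value at $P_m$, subtract from one of them the multiple of the other that lowers this absolute value. Only $1+\dim\mathcal P$ absolute values can occur, so the process stops after a number of steps bounded independently of $m$. Each multiplier is the value at $P_0$ of a quotient of two basis elements evaluated at $P_m$. By \eqref{value} and induction, the heights of the final basis tend to $0$ as $m\to\infty$.

Every subspace $\{F\in\mathcal P:|F(P_m)|\le c\}$ is spanned by part of this basis. A ball for $\|\cdot\|_{u^{-1}P,\lambda}$ in $\mathcal P$ is the intersection of the preimages of such subspaces under the finitely many divided partial derivatives. It does not depend on $m$, so it has height zero and is defined over $k$. This proves the claim.

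Let $L_0$ be a finitely generated extension of $k$ over which $\phi$, $W$ and $P_0$ are defined. Each $\sigma\in\Aut(M/L_0)$ extends to an isometry of the perfect closure of $L$ that fixes $P$. By the claim, the norms centered at $u^{-1}P$ and at $\sigma(u)^{-1}P$ coincide. Truncations of $u$ map polydiscs of radii $\lambda$ onto polydiscs of radii $\lambda$. Composing with them, we get
\begin{equation}
\label{branch}
\|F\|_{\kappa P,\lambda}=\|F\|_{P,\lambda}\quad(F\in M[X,Y]),\qquad\kappa=(\kappa_1,\kappa_2)=u\,\omega(\sigma)^{-1}u^{-1}.
\end{equation}
By Lemma~\ref{monodromy}(i) we can choose $\sigma$ with $\kappa_1\ne1$. Replacing $\sigma$ by $\sigma^{p^n}$ makes $\kappa$ arbitrarily close to $1$ and keeps its nontrivial components nontrivial.

Suppose that $\phi_2$ is defined over $k$. Then $e(y)=0$, so the same argument applies with $u_2$ replaced by $1$ and with any $\lambda_2>0$. Letting $\lambda_2\to0$, we find that $f(X,y)$ has the same norm on the discs of radius $\lambda_1$ about $x$ and about $\kappa_1x$. We can arrange that $\mu=|(\kappa_1-1)x|$ exceeds $\lambda_1$ and is not the distance from $x$ to a root of $f(X,y)$. The second norm is then the norm on the disc of radius $\mu$ about $x$. This is strictly larger than the first, because $x$ is a root. So $\phi_2$ is not defined over $k$. As a group is not the union of two proper subgroups, we can choose $\sigma$ with $\kappa_1\ne1$ and $\kappa_2\ne1$.

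\emph{Step 3: the asymptote.} Assume in this step that $|y|>1$. Write $f(P+Z)=c(\tilde f(Z)+f_1(Z))$, where $0\ne\tilde f\in M[Z_1,Z_2]$ and the coefficients of $f_1$ have absolute value less than $1$. Every zero of $\tilde f$ is the reduction of $P'-P$ for some $P'\in W(\overline L)$. Such a point $P'$ embeds $L$ in $\overline L$, and so determines one of the finitely many poles of $x$. If two such points determine the same pole, then they induce the same absolute value on $L$, so the corresponding translates of $\tilde f$ are proportional. Hence the curve $\tilde f=0$ is a finite union of cosets of its stabilizer. Up to a scalar, $\tilde f$ is therefore a product of factors $B-c_i$, where $B=B_1(Z_1)+B_2(Z_2)$ is a nonzero additive polynomial and $c_i\in M$.

Take $\kappa$ so close to $1$ that $\xi=(\kappa-1)P$ satisfies $|f_1(\xi)|\le1$. Applying \eqref{branch} to $f$, with $\lambda_1=\lambda_2$ near $1$, bounds $|\tilde f(\xi)|$, and so also $|B(\xi)|$, by $\lambda_1^{\deg f}$. Let $E$ be the completion of $\overline L/\{z:|z|\le1\}$ for $\log^+|\cdot|$, which is a $\bD_M$-vector space. We have found the nontrivial relation
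$$B_1(\kappa_1-1)x+B_2(\kappa_2-1)y=0\quad\text{in }E.$$
Multiply it by $\tau^n$ and keep the polynomial parts. This gives infinitely many $M$-independent additive polynomials whose values at $P$ have poles of bounded order at $P_0$. Some nontrivial combination $S(y)-T(x)$ is therefore finite at $P_0$, and $S,T\ne0$. Thus $y=\beta x$ in $E$, where $\beta=S^{-1}T\in M(\tau)$. Applying \eqref{branch} to $S(Y)-T(X)$ gives $\kappa_2\beta=\beta\kappa_1$.

It follows that $\phi_{1,t}$ and $\psi=\beta^{-1}\phi_{2,t}\beta$ lie in the centralizer $\mathcal E$ of $\kappa_1-1$ in $M(\tau)$. Since $\kappa_1-1$ has negative degree, the skew field $\mathcal E$ embeds in a finite dimensional division algebra, and so is finite over its own center. View $\mathcal E$ inside $M((\tau))$. Its nonzero central elements commute with $\phi_{1,t}$, so they have $\tau$-adic order zero. Hence all nonzero elements of $\mathcal E$ have order zero, and taking the constant term embeds $\mathcal E$ in $M$. The constant term of $\psi$ is $\theta^{p^s}$ for some $s\in\mathbb Z$. So $\psi$ and $\phi_{1,t}$ have a common power, and Lemma~\ref{special} gives $\Phi_2\beta=\beta\Phi_1$.

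\emph{Step 4: we always have $|y|>1$.} Suppose that $|y|\le1$. Applying \eqref{value} to $\tau^{-Rm}\Phi_2^m(y)$ shows that $y(P_0)$ is small. Subtracting it, we may assume that $|y|<1$. Let $y'=\phi_{2,t}(y)=\theta y+\cdots$. There is an isometric $M$-automorphism of $\overline L$ taking $y$ to $y'$. Let $x'$ be the image of $x$.

The pairs $(x,y)$, $(y,y')$ and $(y',x')$ are balanced, so $(x,x')$ is balanced for $(\phi_1,\phi_1)$. Step 3 gives $x'=\beta'x$ in $E$, where $\beta'$ commutes with $\Phi_1$. As $|x'|=|x|$, the element $\beta'$ has degree $0$, and its leading coefficient lies in $\bF_d$. Thus the residue of $x'/x$ is a root of unity. Choose $a,b>0$ with $|x^ay^b|=1$. Then $x^ay^b$ and $x'^ay'^b$ have the same residue, so $\theta^b$ is a root of unity. This is false.

\emph{Step 5: conclusion.} By Steps 3 and 4, the identity component $H$ of the group $S(Y)=T(X)$ is special. Its points above torsion values of $X$ are small. Choose $y''\in\overline L$ with $(x,y'')\in H$. Then $(x,y-y'')$ is balanced and $|y-y''|\le1$. Step 4, applied to this pair, forces $y-y''\in M$. So $W$ is a translate of $H$.
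\end{proof}

A subset of an irreducible variety $V$ is \emph{$N$-thin} if it lies in a hypersurface of degree at most $N$ that does not contain $V$. We call $V$ \emph{$N$-free} if it is irreducible of degree at most $D$, no coordinate is constant on it, and its stabilizer contains no special subgroup $H\ne0$ of degree at most $N$.

\begin{prop}
\label{small}
For every sufficiently large uniform $N$ and every $N$-free $V$, the set $\{x\in V:\hhat(x)\le(h(\phi)+h(V))/N\}$ is $N$-thin.
\end{prop}

\begin{proof}
Take an ultraproduct of counterexamples, normalized by $h(\phi)+h(V)$. Then the small points are dense in $V$, and no nonzero special subgroup stabilizes $V$. The equations of $V$ are cut out by evaluations at small points, so $h(V)=O(h(\phi))$. Hence $h(\phi)>0$, and we may assume that $\phi_1$ is not defined over $k$.

Renumber so that $x_1,\dots,x_n$ is a transcendence basis of $M(V)$. Take $M_1$ as in Lemma~\ref{fibers}, enlarged to an algebraically closed countable field of definition for $\phi$ and $V$. Let $a\in V$ be small and generic over $M_1$. Let $W$ be a component through $a$ of the fiber $x_2=a_2,\dots,x_n=a_n$. It is a curve on which $x_1$ is nonconstant, and it has dense small points by Lemma~\ref{fibers}.

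Apply Lemma~\ref{curves} to each projection of $W$ to an $(x_1,x_j)$-plane. It follows that $W=a+H$ for a special curve $H$. Since $H$ is defined over $M_1$ and $a$ is generic, $H$ stabilizes $V$. This is a contradiction.
\end{proof}

\subsection{Points close to the stabilizer}
The stabilizer of an $N$-free variety may have positive dimension. This is what separates the two parts of Theorem~\ref{main}.

\begin{lemma}
\label{stabilizer}
For each $V$ of degree at most $D$ there is a matrix $\pi$ over $K\{\tau\}$, of uniformly bounded size and degree, whose kernel stabilizes $V$ and such that
$$h(\pi)+h(\pi(y-y'))\ll1+h(V-y)+h(V-y')\qquad(y,y'\in K^g).$$
If $V$ has finite stabilizer, we may take the identity for $\pi$.
\end{lemma}

\begin{proof}
The stabilizer is cut out by additive polynomials of uniformly bounded degree, as one sees in an ultraproduct. Let $\pi$ be the reduced echelon basis of the additive polynomials of at most that degree vanishing on it. If the inequality fails, take an ultraproduct normalized by its left side. Then $V-y$ and $V-y'$ are defined over $k$. They determine $\pi$ and $\pi(y-y')$, which are thus fixed by $\Aut(M/k)$ and have height zero. This is a contradiction. If the stabilizer is finite, they determine $y-y'$ up to finitely many choices, and the same argument applies.
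\end{proof}

From now on we only assume that $\Gamma$ is a divisible $\bF_p[\Phi]$-submodule of $K^g$, of rank $\rho$ over $\bF_p[\Phi]$. A $\phi$-submodule of rank $\rho_0$ lies in one of these with $\rho\ll\rho_0$, namely the divisible hull of the product of its projections.

We have $\hhat(a(\Phi)x)=d^{\deg a}\hhat(x)$. So $\hhat$ extends continuously to $\Gamma\otimes\bF_p((\Phi^{-1}))$. Let $\Gamma_\infty$ be the quotient by the vectors of height zero. Its balls are compact, and multiplying the radius by $d$ multiplies the Haar measure by at most $p^\rho$. We measure diameters with $\hhat$. The usual packing argument gives the following statement, both for $\Gamma_\epsilon$ and (without the condition on $\epsilon$) for $\Gamma_\infty$.
\begin{equation}
\label{cover}
\parbox{0.82\textwidth}{If $\lambda\ge2$ and $s/\lambda\ge4\epsilon$, then a set of diameter at most $s$ is a union of at most $\lambda^{C\rho}$ sets of diameter at most $s/\lambda$.}
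\end{equation}
The \emph{$n$-th shell} is the set of $x$ with $d^{n-1}<\hhat(x)\le d^n$.

\begin{prop}
\label{shells}
For every sufficiently large uniform $N$, there is a uniform $C$ with the following property. Let $V$ be $N$-free, let $\pi$ be as in Lemma~\ref{stabilizer}, and let $\Lambda=(2+\rho)^C$. Then the $w\in\Gamma_1$ with
\begin{equation}
\label{close}
\hhat(w)\ge\Lambda\big(h(\phi)+h(\pi)+h(\pi(w))\big)
\end{equation}
lie in at most $C\rho\log(2+\rho)$ shells.
\end{prop}

\begin{proof}
Put $\pi_0=\tau^{-\deg\pi}\pi$ and $\xi=\pi_0u$. These are matrices over $\cO$.

\emph{Step 1.} Write $\xi=\sum a_l\mu_l$, where the $a_l\in K$ are linearly independent over $k_0$ and the $\mu_l$ are matrices over $k_0[[\tau^{-1}]]$. The left submodule $\mathcal H\subset\cO^g$ generated by the rows of the $\mu_l$ does not depend on the choice of the $a_l$. We claim that, for some uniformly bounded $m_0$, it contains $\tau^{-m_0}\cO^g$ modulo $\tau^{-m_1}$, where $m_1=m_0+R$.

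It is enough to show that $\mathcal H$ has rank $g$ in an ultraproduct with $N\to\infty$. Its span $\Psi$ is defined over the ultraproduct $k_1$ of the fields $k_0$, and $\theta\notin k_1$. By Corollary~\ref{invariance} and Lemma~\ref{special}, the additive polynomials $\beta$ with $\beta u\in\Psi$ define a group whose identity component is special. This group lies in $\ker\pi$, so it is finite. Hence $\Psi$ has dimension $g$, as required.

\emph{Step 2.} Let $U$ be a left $\bF_p((\tau^{-R}))$-space of column vectors in $\bD_K^g$, of dimension at most $\rho$. We claim that the nonzero $z\in U$ with $\deg(\xi z)\le\deg z-m_1$ have $\ll\rho$ different degrees.

Fix a nontrivial real valuation $v$ of $K$ over $k_0$; its residue field is $k_0$. Modulo $\tau^{-m_1}$ only boundedly many $a_l$ are needed, and we can choose them with distinct valuations. Let $\mathcal B$ be the $k_0$-span of the $p^i$-th roots, for $i<m_1$, of the first $m_1$ coefficients of the vectors in $U\cap\cO^g$. It has dimension $\ll\rho$, so $v$ takes $\ll\rho$ values on its nonzero elements.

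Given $z$ as in the claim, choose $n$ so that $z'=\tau^{-Rn}z$ has $-R<\deg z'\le0$. Then
$$\sum_la_l^{d^{-n}}(\tau^{-Rn}\mu_l\tau^{Rn})z'\equiv0\pmod{\tau^{-m_1}},$$
and by Step 1 not all the terms vanish. Taking a suitable coefficient gives $\sum a_l^{d^{-n}}b_l=0$, with $b_l\in\mathcal B$ not all zero. So $v(b_l)-v(b_{l'})=d^{-n}v(a_{l'}/a_l)$ for some $l\ne l'$. For fixed $l,l'$, draw one such edge for each $n$ that occurs, with vertices in $v(\mathcal B\setminus\{0\})$. A signed sum of distinct powers of $d$ is never zero, so this graph is a forest. It therefore has $\ll\rho$ edges, and the claim follows.

\emph{Step 3.} Put $\rho'=2+\rho$ and $h_0=h(\phi)+h(\pi)$. Let $m=\lceil C_1\log\rho'\rceil$ for a large uniform $C_1$, and take $C$ so that $\Lambda\ge d^{2m}$. Consider finitely many solutions $w_j$ of \eqref{close}. Put $B=d^{-m}\min\hhat(w_j)$, so that $h_0\le d^{-m}B$. Define $n_j>m$ by $d^{n_j-1}B\le\hhat(w_j)<d^{n_j}B$.

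Among the bases of $\Gamma_\infty$ consisting of points of $\Gamma$ with $\hhat<B$, choose $x=(x_l)$ with determinant of maximal absolute value. By Cramer's rule, a vector with $\hhat<d^nB$ has coordinates of degree at most $n$. Taking polynomial parts, we find
$$w_j'=\sum_la_{jl}(\Phi)x_l,\qquad\deg a_{jl}\le n_j+1,\qquad\hhat(w_j-w_j')\le\rho'B.$$
Put $l_j=R(n_j+1)$, and consider the following matrices over $K[\tau^{-1}]$, which have $s\le g\rho$ columns:
$$\alpha_j=\tau^{-l_j}\big(a_{jl}(\Phi)\big)_l,\qquad\beta_j=\tau^{-l_j}\pi_0\tau^{l_j}\alpha_j.$$
They have height $\ll h_0$ by \eqref{heights}. Moreover $h(\alpha_j(x))\gg B$, while \eqref{close} gives $h(\beta_j(x))\ll\rho'd^{-m}B$.

Let $\mathcal R\subset(\cO/\tau^{-m}\cO)^s$ be generated by the rows of all the $\beta_j$. Suppose that it contains all rows of some $\tau^{-m_1}\alpha_j$. By Cramer's rule, each of them is congruent to a $K$-linear combination of at most $ms$ rows of matrices $\tau^{-i}\beta_{j'}$, with coefficients of joint height $\ll msh_0$. Evaluate at $x$, using \eqref{evaluation} for the terms of degree at most $-m$. We obtain $B\ll m\rho'^2p^{-m}B$, which is false for large $C_1$.

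So for each $j$ some row of $\tau^{-m_1}\alpha_j$ lies outside $\mathcal R$. By the theory of elementary divisors over $\cO$, there is a column $z\in\cO^s$ that is annihilated modulo $\tau^{-m}$ by $\mathcal R$ but not by $\tau^{-m_1}\alpha_j$. The columns annihilated by $\mathcal R$ form a right vector space over the infinite field $K$, so one $z$ serves for all $j$.

Split $z$ into blocks $z_l\in\cO^g$, and let $U$ be the $\bF_p((\tau^{-R}))$-span of the $u^{-1}z_l$. It contains
$$\zeta_j=u^{-1}\tau^{l_j}\alpha_jz=\sum_la_{jl}(\tau^R)u^{-1}z_l.$$
We have $l_j-m+m_1<\deg\zeta_j\le l_j$ and $\deg(\xi\zeta_j)\le l_j-m$. By Step 2, the $\zeta_j$ have $\ll\rho$ different degrees. Hence the $n_j$ take $\ll m\rho$ values.
\end{proof}

\subsection{Counting}
We can now combine the three propositions.

\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on $g+\dim V$, for all $D$ and all $\bF_p[\Phi]$-modules $\Gamma$ as above. We may assume that $V$ is irreducible of positive dimension. A coordinate that is constant on $V$ can be dropped. Fix $N\ge D$ large enough for Propositions~\ref{large}, \ref{small} and \ref{shells}, and let $\epsilon$ be small in terms of $N$.

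Suppose that a special subgroup $H\ne0$ of degree at most $N$ stabilizes $V$. Then $V^\circ$ is empty. Choose a coordinate projection that restricts to an isogeny on $H$, and let $G$ be its kernel. Then $V=(V\cap G)+H$, and $\Gamma'=(\Gamma+H)\cap G$ has rank at most $\rho$. On $H$, every coordinate is tied to the projected ones by an additive equation of degree at most $N$. Passing to the limit under $\Phi$, we see that the canonical height of a point of $H$ is $\ll$ that of its projection. Hence $V\cap\Gamma_\epsilon\subset(V\cap G\cap\Gamma'_{C\epsilon})+H$, and the inductive hypothesis applies.

We may therefore assume that $V$ is $N$-free. It is enough to cover $V\cap\Gamma_\epsilon$ by $(2+\rho)^{C(1+\rho)^2}$ sets that are $N$-thin, and by $C^{1+\rho}$ such sets if $V$ has finite stabilizer. Indeed, a thin set lies in a subvariety $W\subset V$ of smaller dimension and bounded degree, and $V^\circ\cap W\subset W^\circ$; while if the stabilizer is infinite, then $V^\circ$ is empty.

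Let $Z$ be the union of the translates, contained in $V$, of nonzero special subgroups of degree at most $N$. The translates of one subgroup lie in a proper subset of the form $V\cap(V-a)$. So $Z$ is a union of boundedly many thin sets, by Lemma~\ref{special}(iii). It remains to cover $X=(V\cap\Gamma_\epsilon)\setminus Z$. By Noetherianity of the space of tuples of hypersurface sections of $V$, it suffices to cover each finite subset $Y\subset X$.

Call a shell \emph{bad} if it contains a solution of \eqref{close}. If $V$ has finite stabilizer, we take $\pi$ to be the identity and $\Lambda$ to be a large uniform constant; then no shell is bad. In general we take $\Lambda$ from Proposition~\ref{shells}. Let $\Lambda'=C_2\Lambda$ for a large uniform $C_2$. Let $F(j)$ be the largest number of thin sets needed for a finite $Y\subset X$ such that $Y-Y$ meets at most $j$ bad shells, and put $F(-1)=0$. We will show that
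\begin{equation}
\label{count}
F(j)\le C^\rho F(j-1)+\Lambda^{C(1+\rho)}.
\end{equation}
This gives both bounds, on taking $j=0$ or $j\le C\rho\log(2+\rho)$.

If a subset of $V$ of diameter at most $s$ is not thin and contains $y$, then Proposition~\ref{small}, applied to $V-y$, gives
\begin{equation}
\label{fat}
h(\phi)+h(V-y)\le Ns.
\end{equation}
Assume that $Y$ is not thin. Let $s$ be the least diameter of a subset of $Y$ that is not thin, and let $y_0$ lie in such a subset. Then $s\ge1/N$ by \eqref{fat}. Let $b=d^n$ if the $n$-th shell is the highest bad shell meeting $Y-Y$, and let $b=0$ if there is none. Let $Y_1$ be the set of $y\in Y$ with $\hhat(y-y_0)\le\max(b,\Lambda's)$, and let $Y_2=Y\setminus Y_1$.

If $b\le\Lambda's$, then by \eqref{cover} the set $Y_1$ is a union of $\Lambda^{C\rho}$ sets of diameter at most $s/2$, and these are thin. Otherwise $Y_1$ is a union of $C^\rho$ sets of diameter at most $b/d$, each of which needs at most $F(j-1)$ thin sets.

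We next show that $Y_2-y_0$ meets at most $C^{1+\rho}$ shells. From each shell that it meets, say the $n$-th, choose a point. Approximate this point within $2\epsilon$ by some $\gamma\in\Gamma$, and form $\Phi^{-n}\gamma\in\Gamma_\infty$. These vectors lie in a ball of radius $2$, which is a union of $C^\rho$ sets of diameter at most $1/(2dN)$. If one of these sets received $N^2$ of the vectors, then $N$ of the chosen points would satisfy the hypotheses of Proposition~\ref{large} for $V-y_0$, by \eqref{fat}. This is impossible, because $Y\cap Z=\emptyset$.

Finally, split the set of $y\in Y_2$ with $y-y_0$ in the $n$-th shell into $\Lambda^{C\rho}$ sets of diameter at most $d^n/\Lambda'$. Note that $d^n/\Lambda'>s$. Suppose that one of these sets, containing a point $y$, is not thin. Then \eqref{fat} and Lemma~\ref{stabilizer} give
$$h(\phi)+h(\pi)+h(\pi(y-y_0))\ll d^n/\Lambda'.$$
For large $C_2$ this makes the $n$-th shell bad, although $d^n>b$. Hence all these sets are thin. This proves \eqref{count}, and with it the theorem.
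\end{proof}

\section{Lower bounds}
\label{lower}

Part (b) of Theorem~\ref{main} has the right order of growth. The submodule generated by $\bF_{q^n}\times\bF_{q^n}$ has rank at most $2n$, and it contains $q^n-1$ points of the curve $xy=1$.

The next result shows that the bound in part (a) cannot be replaced by $c^{1+\rho}$, even for a fixed module and a fixed variety.

\begin{theorem}
\label{example}
Let $\phi_1=\phi_2=\psi$ be the Carlitz module, $\psi_t(x)=\theta x+x^q$, and let $V$ be the line $y=\theta x$. Then $V$ contains no translate of a nonzero special subgroup. For infinitely many $\rho$, there is a submodule $\Gamma$ generated by $\rho$ points over $\overline{\bF_q(\theta)}$ such that $V\cap\Gamma$ has at least $\rho^{\rho/8}$ elements.
\end{theorem}

\begin{proof}
The line $V$ is not a submodule, so it is not special, by Lemma~\ref{special}.

Let $n\ge1$, and put $\vartheta=\theta^{1/q^n}$ and $m=(n+1)q^n$. For every scalar $e$ we have
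$$e\,\psi_t(x)=\psi_t(e^{1/q}x)+\theta(e-e^{1/q})x.$$
By induction, for $j\le n$ there are $e_{ij}\in\bF_q[\vartheta]$ of degree at most $m$ in $\vartheta$ such that
$$\theta\,\psi_{t^j}(x)=\sum_{i\le j}\psi_{t^i}(e_{ij}x).$$
Let $\Gamma_0$ be the $\psi$-submodule generated by the $\vartheta^i$ with $m\le i<3m$. Then $\Gamma=\Gamma_0\times\Gamma_0$ has $\rho=4m$ generators.

Let $v_0,\dots,v_n$ lie in the $\bF_q$-span of the $\vartheta^i$ with $m\le i<2m$, and put $x=\sum_j\psi_{t^j}(v_j)$. The last identity shows that $(x,\theta x)\in\Gamma$. If $v_j\ne0$, then the degree of $\psi_{t^j}(v_j)$ in $\vartheta$ lies in $[mq^j,2mq^j)$, and these intervals are disjoint. So we obtain $q^{m(n+1)}$ distinct points of $V\cap\Gamma$. Since $\rho\le q^{2(n+1)}$, this number is at least $\rho^{m/2}=\rho^{\rho/8}$.
\end{proof}

\end{document}
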